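\documentclass[12pt]{article}
\usepackage{times,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\1}{{\bf 1}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\bK}{{\bf K}}
\newcommand{\bP}{{\bf P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\pf}{\noindent{\it Proof.}\ }
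\newcommand{\qed}{\hfill\rule{2mm}{2mm}\medskip}
\def\paral{/\kern-0.55ex/}

\begin{document}
\renewcommand{\thefootnote}{}

\title{A Hodge theorem for Brownian loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotetext{key words: loop space, Brownian bridge, differential forms,
$L^2$ cohomology, harmonic forms, Clark--Ocone formula, Morse index.}

\begin{abstract}
The $L^2$ de Rham complex of $H$-forms is constructed, in every degree, on
the space of pinned paths in a compact Riemannian manifold with its Brownian
bridge measure. For simply connected manifolds of positive Ricci curvature,
and more generally under a condition on conjugate points, we show that the
exterior derivative has closed range and that the $L^2$ harmonic forms give
the real singular cohomology of the loop space. The measure carries no
weight and the time interval is arbitrary.
\end{abstract}

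Let $M$ be a compact connected Riemannian manifold of dimension $n\ge2$. For
$x_0,y_0\in M$ and $T>0$ let $\Omega$ be the space of continuous paths
$\sigma:[0,T]\to M$ from $x_0$ to $y_0$, with the Brownian bridge measure
$\mu$. For $x_0=y_0$ this is the based loop space. A principal motive for
the study of differential forms on path spaces has been the hope of a Hodge
theorem
\begin{equation}\label{hodge}
\ker\Delta^q\;\cong\;H^q(\Omega;\R),\qquad q=0,1,2,\dots,
\end{equation}
where $\Delta^q=dd^*+d^*d$ acts on $q$-forms which are square integrable for
$\mu$.

In the presence of curvature the Bismut tangent spaces are not closed under
Lie brackets, so their exterior powers are unsuitable for defining $d$.
Elworthy and Li \cite{EL03}, \cite{EL08} replace them by Hilbert spaces
$\HH^q_\sigma$ of $q$-vectors, obtained by conditioning the derivative of an
It\^o map. We use the elements of these spaces which are tangent to
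$\Omega$, and write $\LL^q$ for the resulting space of $L^2$ $H$-$q$-forms;
see \S1.1. Our result is the following.

\medskip
\noindent{\bf Theorem.} {\it For every $q$, exterior differentiation of
smooth cylindrical forms is closable as an operator from $\LL^q$ to
$\LL^{q+1}$. Denote its closure by $d$. Suppose that $M$ is simply connected
and that
\begin{quote}
{\rm (C)}\quad every unit speed geodesic $[0,\infty)\to M$ starting at $y_0$
has infinitely many conjugate times.
\end{quote}
Then, for all $x_0$, $T$ and $q$, the operator $d$ has closed range and
$$\ker\Delta^q\;\cong\;
\frac{\ker(d:\LL^q\to\LL^{q+1})}{{\rm Image}(d:\LL^{q-1}\to\LL^q)}
\;\cong\;H^q(\Omega;\R).$$
In particular $\LL^q={\rm Image}\,d\oplus\ker\Delta^q\oplus{\rm Image}\,d^*$,
and the non-zero spectrum of $\Delta^q$ is bounded away from zero.}
\medskip

Condition (C) holds whenever the Ricci curvature is positive. Some condition
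on the metric is needed, since Eberle \cite{Ebe02} found compact simply
connected manifolds for which $\Delta^0$ has no spectral gap.

On flat Wiener space the $L^2$ cohomology was computed by Shigekawa
\cite{Shi86}. On unpinned Riemannian path spaces the Hodge decomposition of
one-forms is in \cite{EL08}, see also \cite{EL06}, and Elworthy and Yang
\cite{EYa13} showed that harmonic one-forms vanish. For loop groups, with a
flat connection, Fang and Franchi \cite{FF97} constructed the Hodge--Kodaira
operator, and Aida \cite{Aid11} proved the vanishing of harmonic one-forms
for the pinned measure. L\'eandre \cite{Lea96} recovered the cohomology of
loop spaces from complexes of regular forms, which are not Hilbert complexes.
The closest statement to ours is that announced by Kusuoka \cite{Kus91}, see
\cite[\S2]{Aid11}, for a submanifold of Wiener space standing in for
$\Omega$. There the harmonic $q$-forms map onto the $q$-th cohomology, and
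the map is injective for $q=0,1$.

Our proof works only with the final portion $[T-\ep,T]$ of the path, for
small $\ep$. On that portion tangent vectors have size $\sqrt\ep$, so
cut-off functions cost little and the measure concentrates on geodesics. The
earlier part of the path is free, and is handled by Yang's Clark--Ocone
formula for forms \cite{Yan11}. Several other ingredients are borrowed. We
use Milnor's broken geodesics \cite{Mil63}, c.f.\ Eberle \cite{Ebe03}, with
auxiliary Gaussian variables as in the Hubbard--Stratonovich transformation,
and the semi-classical bridge of Elworthy and Truman \cite{ET81}.
Localisation near critical points follows Witten \cite{Wit82}; for functions
on pinned path spaces it has been developed by Aida \cite{Aid15},
\cite{Aid25}. The vector field estimate in \S3.1 is in the spirit of Donnelly
and Xavier \cite{DX84}. We do not treat free loops, and we obtain no explicit
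bounds for the spectral gaps.

In \S1 we give a workable description of the norm on $H$-forms, using the
$q$-vector fields of \cite{EL03}. In \S2 the bridge measure is represented
locally by a family of diffusions, which gives closability and local homotopy
formulae. In \S3 condition (C) is used to compute the cohomology of a reduced
complex, and in \S4 these results are combined to prove the Theorem.

Complexes are Hilbert complexes in the sense of \cite{BL92}, and chain maps
are bounded. An exterior product of orthonormal vectors has norm one. We
write $\EE(\phi)=\|d\phi\|^2+\|d^*\phi\|^2$, with
$\Dom\EE=\Dom d\cap\Dom d^*$. Constants $C$ may depend on $M$, $x_0$, $y_0$,
$T$, on degrees and exponents, and on parameters already fixed, but never on
$\ep$ or on the path.

\section{Spaces of forms on the loop space of $M$}

{\bf 1.1 \hskip5pt The norm of an $H$-form.}
Embed $M$ isometrically in $\R^m$ and let $X(x):\R^m\to T_xM$ be the
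orthogonal projection. For $B$ the canonical Brownian motion on
$(C_0\R^m,\PP)$ consider
\begin{equation}\label{sde}
dx_t=X(x_t)\circ dB_t+Z_t\,dt,
\end{equation}
starting from $x_0$. First take $Z=0$, with flow $\xi_t$ and It\^o map $\I$.
By \cite{EY93}, \cite{ELL99} the normal component of $dB$, parallel
translated back to $x_0$, defines a Brownian motion $\beta$ independent of
$x$. Moreover $T\xi_t=\paral_t\,g_t$, where $\paral_t$ is parallel
translation and
\begin{equation}\label{g}
dg_t=\sum_a A^a_tg_t\,d\beta^a_t+A^0_tg_t\,dt,\qquad g_0=1.
\end{equation}
Here the $A^a_t$ are shape operators and $A^0_t$ is $-\frac12Ric^\#$, all
read in the parallel frame. They depend only on $x$ and are uniformly
bounded. So $\sup_t(|g_t|+|g_t^{-1}|)$ has moments of all orders for the
expectation $\E_\beta$ over $\beta$, bounded uniformly in $x$.

Along any semimartingale, and in particular for $\mu$-almost all $\sigma$,
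we take (\ref{g}) as the definition of $T\xi_t$. We shall use drifts $Z_t$
depending on $x_t$, on an earlier position, and on a parameter. For these
$\beta$ is still independent of $x$, because $x$ is determined by the
tangential component of the noise. If $B$ is varied in a Cameron--Martin
direction $u$, and the parameter is also varied, the variation of $x$ is
\begin{equation}\label{var}
v_t=T\xi_t(h_t),\qquad h_0=0,\qquad
T\xi_t(\dot h_t)=X(x_t)\dot u_t+\hat Z_t,
\end{equation}
where $\hat Z_t$ is the covariant variation of $Z_t$ in all its arguments.

As in \cite{EL03}, $\HH^q_\sigma$ is the image of $\E_\beta\wedge^qT\I$, with
the quotient norm. Its elements $V$ have values $V_t\in
T_{\sigma(t_1)}M\otimes\dots\otimes T_{\sigma(t_q)}M$ for $t\in[0,T]^q$. Let
$\HH^q_{\sigma,0}$ be the closed subspace of those tangent to $\Omega$, that
is, with $V_t=0$ whenever some $t_i=T$. For a cylindrical $q$-form $\phi$ let
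$|\phi|_\sigma$ be its norm as a functional on $\HH^q_{\sigma,0}$. Then
$\LL^q$ is the Hilbert space obtained from the smooth cylindrical $q$-forms
with
$$\|\phi\|^2=\int_\Omega|\phi|^2_\sigma\,d\mu(\sigma).$$
It consists of the $L^2$ sections of $(\HH^q_{\cdot,0})^*$.

Set $H=L^{2,1}_0([0,T];T_{x_0}M)$ and $H_0=\{h\in H:h_T=0\}$. Let
$|\phi|_{\sigma,\beta}$ be the norm of $\phi\circ\wedge^q(T\xi_\cdot)$ on
$\wedge^qH_0$.

\begin{lemma}\label{moments}
For $1\le p<\infty$,
\begin{equation}\label{equiv}
C^{-1}|\phi|_\sigma\le\big(\E_\beta|\phi|_{\sigma,\beta}^p\big)^{1/p}
\le C|\phi|_\sigma .
\end{equation}
Similarly the norm of $\phi$ on $\HH^q_\sigma$ is uniformly equivalent to
$(\E_\beta|\I^*\phi|^p)^{1/p}$.
\end{lemma}

\pf Fix $\sigma$ and work in the parallel frame. Write $\phi$ as a finite sum
of terms $\phi_t(v^1_{t_1},\dots,v^q_{t_q})$. For $s\in[0,T]^q$ let $t>s$
mean that $t_i>s_i$ for all $i$. The $L^2$ kernels of
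$\phi\circ\wedge^q(T\xi_\cdot)$ on $\wedge^qH$ and of $\I^*\phi$ are,
respectively,
$$\Phi(s)=\sum_{t>s}\phi_t\circ(g_{t_1}\otimes\dots\otimes g_{t_q}),\qquad
\check\Phi(s)=\Phi(s)\circ(g_{s_1}^{-1}\otimes\dots\otimes g_{s_q}^{-1}).$$
With $\|\cdot\|_p$ the norm for $\E_\beta$, we claim that for $p\ge2$
\begin{equation}\label{reverse}
\int\|\Phi(s)\|_p^2\,ds\le C\int|\E_\beta\Phi(s)|^2ds,
\end{equation}
and that the same holds for $\check\Phi$.

Let $\Phi^r$, $\check\Phi^r$ be the conditional expectations given $\beta$ up
to time $r$. Let $s^{i,r}$ be $s$ with $s_i$ replaced by $s_i\vee r$, and let
a superscript $(i)$ denote action on the $i$-th factor. The conditional
expectation of $\otimes_ig_{t_i}$ is a non-random matrix, Lipschitz in $r$,
times $\otimes_ig_{t_i\wedge r}$. Only the factors with $t_i>r$ contribute to
its martingale part. For $\check\Phi$ the same reasoning singles out the
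factors with $s_i<r<t_i$. Summing over $t$,
\begin{align*}
d\Phi^r(s)&=\sum_{a}\sum_i\Phi^r(s^{i,r})\circ(g_r^{-1}A^a_rg_r)^{(i)}
\,d\beta^a_r,\\
d\check\Phi^r(s)&=\sum_a\sum_{i:\,s_i<r}\check\Phi^r(s^{i,r})\circ
(A^a_rg_rg_{s_i}^{-1})^{(i)}\,d\beta^a_r .
\end{align*}
By It\^o's formula the drift and diffusion coefficients of
$\Psi^r(s)=\Phi^r(s)\circ(g_r^{-1})^{\otimes q}$ are bounded by
$C|\Psi^r(s)|+C\sum_{i:\,s_i<r}|\Psi^r(s^{i,r})|$. Let $f_p(r,s)$ stand for
either $\|\Psi^r(s)\|_p$ or $\|\check\Phi^r(s)\|_p$. Burkholder's inequality,
with Gronwall's lemma in the first case and H\"older's inequality in the
second, gives
$$f_p(r,s)^2\le Cf_2(0,s)^2
+C\sum_{i:\,s_i<r}\int_{s_i}^rf_{2p}(r',s^{i,r'})^2\,dr'.$$
Let $s_{(l)}$ be the $l$-th smallest coordinate of $s$, let $s_{(q+1)}=T$,
and set $n_l(p)=\int f_p(s_{(l)},s)^2ds$. If $s_i<r'<s_{(l)}$ then $r'$ has
rank less than $l$ among the coordinates of $s^{i,r'}$. Therefore
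$$n_l(p)\le C\int f_2(0,s)^2ds+C\sum_{l'<l}n_{l'}(2p).$$
Induction on $l$ bounds $n_{q+1}(p)$ for every $p$, and proves the claim.

The two kernels differ by a factor which, with its inverse, has all moments.
So by (\ref{reverse}) and the inequalities of Minkowski, H\"older and Jensen,
the $L^2(ds)$ norms of $\E_\beta\Phi$ and $\E_\beta\check\Phi$ and the
$L^p(L^2(ds))$ norms of $\Phi$ and $\check\Phi$, $1\le p<\infty$, are all
equivalent. This proves the second assertion. By duality it also shows that
\begin{equation}\label{Gamma}
\HH^q_\sigma=\Gamma(\wedge^qH),\qquad
(\Gamma U)_t=\E_\beta(g_{t_1}\otimes\dots\otimes g_{t_q})\,U_t,
\end{equation}
with uniformly equivalent norms. The matrices in (\ref{Gamma}) are products
of fundamental solutions of linear ordinary differential equations, and so
are invertible. Thus $\HH^q_{\sigma,0}=\Gamma(\wedge^qH_0)$, and the first
inequality in (\ref{equiv}) follows from Jensen's inequality.

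For the second let $\pi h_t=h_t-th_T/T$ be the orthogonal projection onto
$H_0$. Define a cylindrical covector $\phi'$ at $\sigma$ by
$\phi'\circ\Gamma=\phi\circ\Gamma\circ\wedge^q\pi$. Every term of
$\phi'-\phi$ involves the time $T$, so
$|\phi'|_{\sigma,\beta}=|\phi|_{\sigma,\beta}$. Now apply (\ref{reverse}) to
$\phi'$. \qed

Formula (\ref{Gamma}) says that the $q$-vectors
$\overline{\wedge^qT\xi}\,(U)$, $U\in\wedge^qH$, fill out $\HH^q_\sigma$
exactly; compare \cite[\S3.2]{EL03}. From (\ref{equiv}) and the
Cauchy--Schwarz inequality,
\begin{equation}\label{wedge}
|\phi\wedge\psi|_\sigma\le C|\phi|_\sigma|\psi|_\sigma .
\end{equation}

\medskip
\noindent{\bf 1.2 \hskip5pt The Clark--Ocone formula for forms.}
Consider $L^2$ $H$-forms on $C_0\R^m\times\R^N$, for the measure
$\PP\times dc$, with their usual closed exterior derivative \cite{Shi86}. Let
$\F_t$ be generated by $c$ and by $B$ up to time $t$. Let $\bP_t$ denote
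conditional expectation given $\F_t$, followed by projection onto the
directions $(u,\hat c)$ with $\dot u=0$ after time $t$. Define
$\iota_{t,a}$ by $\iota_u\Phi=\sum_a\int\dot u^a_t\,\iota_{t,a}\Phi\,dt$. For
a fixed time $t_0$ set
$$\bP=\bP_{t_0},\qquad
\bK\Phi=\sum_a\int_{t_0}^T\bP_t(\iota_{t,a}\Phi)\,dB^a_t .$$
Both are contractions in $L^2$; for $\bK$ this follows from the It\^o
isometry. They preserve $\Dom d$, and
\begin{equation}\label{CO}
d\bK\Phi+\bK d\Phi=\Phi-\bP\Phi,\qquad d\bP\Phi=\bP d\Phi.
\end{equation}
On the Wiener space of increments after $t_0$ this is
\cite[Theorem 3.1]{Yan11}, or the Clark--Ocone formula in degree zero. The
general case follows on taking the graded tensor product with the complex of
forms in the remaining variables.

Take times $t_0\le t_*\le t_1$. Let the drift in (\ref{sde}) be
$Z_t(x_t;x_{t_*},c)$, zero for $t<t_0$ and independent of $x_{t_*}$ for
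$t<t_*$. Call it {\it regular} if $[0,t_1]$ is divided into finitely many
closed intervals on each of which it is smooth in all variables. In this
setting a smooth cylindrical form is a smooth form in $c$ and finitely many
$x_t$, compactly supported in $c$. Let $\CC_t$ be the closure, in the graph
norm of $d$, of the pull backs of such forms involving only times in $[0,t]$.

\begin{lemma}\label{basic}
For a regular drift, $\bK\CC_{t_1}\subset\CC_{t_1}$ and
$\bP\CC_{t_1}\subset\CC_{t_0}$.
\end{lemma}

\pf By (\ref{CO}) both operators are bounded for the graph norm. So let
$\Phi$ be the pull back of a smooth cylindrical form $\phi$, and count $t_*$
and $t_1$ among the times of $\phi$. Pull $\phi$ back by the stochastic flow
started at time $t$ and take the expectation. This gives a smooth form
$\phi_t$ in $c$, $x_t$ and the variables of $\phi$ prior to $t$. It depends
piecewise continuously on $t$ in the $C^\infty$ topology. By the Markov
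property and (\ref{var}), $\phi_t$ pulls back to $\bP_t\Phi$, and
$\iota_{X^a}\phi_t$ pulls back to $\bP_t(\iota_{t,a}\Phi)$. Here the vector
field $X^a=X(\cdot)e_a$ acts in the variable $x_t$. In particular
$\bP\Phi\in\CC_{t_0}$.

For a partition $(s_l)$ of $[t_0,t_1]$ consider the smooth cylindrical form
$$\sum_l\sum_a\big(x^a_{s_{l+1}}-x^a_{s_l}-(s_{l+1}-s_l)Z^a_{s_l}\big)\,
\iota_{X^a}\phi_{s_l}.$$
In $\R^m$ the It\^o differential $dx_t-Z_tdt$ is $X(x_t)dB_t$ plus a drift
normal to $M$, and $X(x_t)$ annihilates normal vectors. All integrands are
piecewise continuous in $t$ with values in the spaces ${\mathbb D}^{1,p}$,
together with their derivatives in $c$. Hence the pull backs of these Riemann
sums converge to $\bK\Phi$ in $L^2$, together with their first derivatives.
\qed

Taking $Z=0$, $t_0=0$, $N=0$, and using Lemma \ref{moments}, we obtain a fact
about the unpinned space which will be needed in \S3.2.

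\begin{corollary}\label{path}
On the paths from $x_0$ over $[0,t_1]$, with Brownian motion measure, $d$ is
closable on $L^2$ $H$-forms. Closed forms of positive degree are exact, and
closed functions are constant.
\end{corollary}

\section{A family of diffusions near the end point}

In this section $M$ is any compact connected manifold and $b>0$ is fixed.

\medskip
\noindent{\bf 2.1 \hskip5pt The action.}
Choose $\rho_0$ smaller than the convexity radius, and such that the Hessian
of $\frac12\dist(\cdot,y_0)^2$ is within $1/10$ of the identity on the ball
of radius $\rho_0$ about $y_0$. Choose an integer $k\ge2$ with
$\sqrt{2(b+3)/k}\le\rho_0/2$, and set $N=m(k-1)$. For $\theta>0$,
$c=(c_1,\dots,c_{k-1})\in\R^N$ and $0<s\le1$ define
\begin{equation}\label{action}
S_s(x,c)=\min\Big\{\frac12\int_0^s|\dot\gamma|^2
+\frac1{2\theta}\sum_{0<j/k<s}|\gamma(j/k)-c_j|^2\Big\},
\end{equation}
the minimum being over paths in $M$ with $\gamma(0)=y_0$, $\gamma(s)=x$. Put
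$$W=S_1,\qquad U_a=\{(x,c):W(x,c)<a\},\qquad U_a(x)=\{c:(x,c)\in U_a\}.$$
The sets $U_a$ are relatively compact. The energy of a path on $[0,1]$ means
$\frac12\int_0^1|\dot\gamma|^2$.

\begin{lemma}\label{morse}
If $\theta$ is small enough then $W$ is smooth on $U_{b+2}$. There its
minimiser $\gamma_{x,c}$ is unique, has positive second variation and
depends smoothly on $(x,c)$. Moreover, for $a\le b+2$:
\begin{enumerate}
\item[(i)] The critical points of $W(x,\cdot)$ in $U_a(x)$ are the points
$c=(\gamma(j/k))_j$ with $\gamma$ a geodesic from $y_0$ to $x$ of energy less
than $a$. At such a point $\gamma_{x,c}=\gamma$, and the index is at least
that of $\gamma$.
\item[(ii)] The map $c\mapsto\gamma_{x,c}$ is a homotopy equivalence from
$U_a(x)$ to the space of paths from $y_0$ to $x$ of energy less than $a$.
\end{enumerate}
\end{lemma}

\pf For $z\in M^{k-1}$, with $z_0=y_0$ and $z_k=x$, let
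$e(z)=\frac k2\sum_j\dist(z_{j-1},z_j)^2$. This is smooth where $e\le b+3$.
By \cite[\S16]{Mil63} its critical points there are the geodesics, with the
same indices, and $\{e<a\}$ is a deformation retract of the space of paths of
energy less than $a$.

Now $W(x,c)$ is the minimum of $f(z)=e(z)+|z-c|^2/2\theta$. For small
$\theta$ the set $\{f\le b+2\}$ lies in a geodesic ball of radius
$O(\sqrt\theta)$ on which $e<b+3$ and $f$ has positive definite Hessian. So
the minimiser $z=z(x,c)$ is unique and smooth, and $\nabla_cW=(c-z)/\theta$.
This identifies the critical points. On $M^{k-1}$ we have $W(x,\cdot)\le e$,
with equality at the critical points, which gives the bound on the index.

Finally, $c\mapsto z(x,c)$ is a homotopy inverse to the inclusion
$\{e<a\}\subset U_a(x)$. Indeed the straight segment from $c$ to $z$ stays in
$U_a(x)$, and for $c\in\{e<a\}$ the geodesic from $c$ to $z$ stays in
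$\{e<a\}$ by the convexity of $f$. \qed

Fix such a $\theta$, and let $\gamma=\gamma_{x,c}$ with
$(x,c)\in\bar U_{b+1}$. The restriction of $\gamma$ to $[0,s]$ is again a
unique minimiser with positive second variation. So $S$ is smooth near
$(s,\gamma(s),c)$ for $j/k<s\le(j+1)/k$. For $j\ge1$ it extends smoothly to
$s=j/k$, being given by the Hopf--Lax formula with the locally smooth initial
value $S_{j/k}+|\cdot-c_j|^2/2\theta$. For $s\le1/k$ it equals
$\dist(\cdot,y_0)^2/2s$. On each strip,
\begin{equation}\label{HJ}
\partial_sS+\tfrac12|\nabla S|^2=0,\qquad\dot\gamma=\nabla S(\gamma).
\end{equation}
By compactness there are $0<\rho\le\rho_0/2$ and $\Lambda\ge0$ such that,
within distance $\rho$ of all these $\gamma(s)$, the function $S$ is smooth
in this sense and $\Hess S\ge-\Lambda/2$. Any smaller $\rho$ would also do.

We continue $S$ a little beyond $s=1$, this time {\it on the whole of $M$}.
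Extend $W$ from $\bar U_{b+1}$ to a smooth compactly supported function on
$M\times\R^N$. With this initial value (\ref{HJ}) has a smooth solution $S_s$
for $1\le s\le1+\kappa$, for some $0<\kappa\le1$. Its characteristics extend
the last geodesic segment of each $\gamma_{x,c}$ up to $s=1+\kappa$.

\medskip
\noindent{\bf 2.2 \hskip5pt The diffusions.}
Let $\ep>0$ be small, put $t_*=T-\ep$, and relate the two time variables by
$t=T-\ep s$. For a path $x\in\Omega$ set $c(x)=(x_{T-\ep j/k})_j\in\R^N$. Let
$$\tilde\Omega=\Omega\times\R^N,\qquad c=c(x)+\sqrt{\ep\theta}\,w,$$
where $w$ is an independent standard Gaussian vector, and let $\tilde\mu$ be
the law of $(x,c)$. Let $\tilde\LL$ be the Hilbert tensor product of $\LL$
with the Gaussian $L^2$ forms in $w$. The inequalities (\ref{equiv}) and
(\ref{wedge}) remain true for $\tilde\LL$, with $H_0\oplus\R^N$ in place of
$H_0$.

For $(x_{t_*},c)\in U_{b+1}$ and $t\ge t_*$ write
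$\gamma=\gamma_{x_{t_*},c}$ and
$$r_t=\rho^{-2}e^{\Lambda s}\dist(x_t,\gamma(s))^2,\qquad
\Theta_t=\vartheta(r_t).$$
Here $\vartheta:[0,1)\to[0,\infty)$ is smooth and non-decreasing, vanishes on
$[0,\frac12]$, and equals $1/(1-r)$ near $r=1$. Regard $r$ and $\Theta$ as
functions of $(t,x_t)$ with parameters $(x_{t_*},c)$. By (\ref{HJ}), the
first variation formula and the bound on $\Hess S$, where $r<1$ we have
\begin{equation}\label{barrier}
(\partial_t-\ep^{-1}\nabla S\cdot\nabla)\,r\le0,\qquad
|\nabla\Theta|^2\ge C^{-1}\Theta^4-C,\qquad
|\partial^2\Theta|\le C(1+\Theta^3).
\end{equation}
Here $\partial^2$ is any second derivative in $(x_t,x_{t_*},c)$. Define the
tubes
$$\TT(a,l)=\Big\{(x_{t_*},c)\in U_a,\ \sup_{t\ge t_*}r_t<l\Big\},\qquad
G=\TT(b,\tfrac12).$$

There will be two cases, the {\it short} case $s_0=1$ and the {\it long} case
$s_0=1+\kappa$. In either case let $t_0=T-\ep s_0$. In (\ref{sde}) take
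$Z_t=0$ for $t<t_0$, and for $t_0\le t<T$ take
\begin{equation}\label{drift}
Z_t=-\nabla F_t,\qquad
F_t=\ep^{-1}S_s(\cdot,c)+\tfrac12\1_{s\le1/k}\log{\mathfrak j}
+\1_{s\le1}\Theta_t,
\end{equation}
where $\mathfrak j$ is the Jacobian determinant of $\exp_{y_0}$, regarded as
a function near $y_0$. Paths with $(x_{t_*},c)\notin U_{b+1}$ are discarded;
all forms which we pull back will vanish on them. Give $C_0\R^m\times\R^N$
the measure
$$d\QQ=\ep^{-(n+N)/2}\exp\big(-S_{s_0}(x_{t_0},c)/\ep\big)\,d\PP\,dc .$$
Its density is $\F_{t_0}$-measurable. Let $\tau$ be the first time after
$t_*$ at which $r_t=\frac12$, or $T$ if there is none. Note that in the long
case the path is in no way confined between $t_0$ and $t_*$.

\begin{lemma}\label{law}
\begin{enumerate}
\item[(i)] The solution exists on $[0,T)$ and
$\PP\{\sup\Theta\ge l\,|\,\F_\tau\}\le Ce^{-l}$. Given $\F_\tau$, every
moment of $\exp\int_{t_*}^T\Theta_t^3dt$ is bounded by a constant.
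\item[(ii)] The image of $\QQ$ under $(x,c)$ is carried by $\TT(b+1,1)$ and
is at most $C\tilde\mu$. On $G$ it is at least $C^{-1}\tilde\mu$.
\item[(iii)] For each $\eta>0$, the conditional probability given $\F_{t_0}$
that $(x_{t_*},c)\in U_{b+1}$ and
$\sup_{s\le s_0}\dist(x_{T-\ep s},\gamma(s))\ge\eta$ tends to zero
uniformly as $\ep\to0$.
\end{enumerate}
\end{lemma}

\pf By It\^o's formula and (\ref{barrier}), for a suitable $C$ the process
$$\exp\Big(\Theta_t+\tfrac14\int_{t_*}^t|\nabla\Theta|^2-C(t-t_*)\Big)$$
is a positive local supermartingale. It is at most $1$ up to time $\tau$. The
maximal inequality, with the second estimate in (\ref{barrier}), gives (i).

By Girsanov's theorem and It\^o's formula the density of the law of $x$ up to
a time $t_1<T$, with respect to Brownian motion, has logarithm
$$F_{t_0}(x_{t_0})-F_{t_1}(x_{t_1})+\sum(\hbox{jumps of }F)
+\int_{t_0}^{t_1}\big(\partial_tF+\tfrac12\Delta_MF-\tfrac12|\nabla F|^2\big)
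dt,$$
where $\Delta_M$ is the Laplace--Beltrami operator. For $t_1$ near $T$ the
jumps add up to $-|c-c(x)|^2/2\ep\theta+O(1)$. For
$\psi=\frac12\dist(\cdot,y_0)^2$ we have
$\Delta_M\psi=n+\langle\nabla\psi,\nabla\log{\mathfrak j}\rangle$. By this
and (\ref{HJ}) the integrand is $n/(2(T-t))+O(1/\ep)$, plus terms containing
$\Theta$. Those terms are bounded above by (\ref{barrier}), and vanish while
$r\le\frac12$. So with respect to Brownian motion measure times $dc$, the
image of $\QQ$ has density at most
$$C\ep^{-N/2}(T-t_1)^{-n/2}\exp\Big(-\frac{\dist(x_{t_1},y_0)^2}{2(T-t_1)}
-\frac{|c-c(x)|^2}{2\ep\theta}\Big),$$
with a matching lower bound on $\{\tau\ge t_1\}$. The heat kernel
$p_t(\cdot,y_0)$ is comparable to $t^{-n/2}e^{-\psi/t}$ on the ball of radius
$\rho_0$, for small $t$; see \cite[\S5.1]{Hsu02}. The displayed expression is
therefore comparable to the density of $\tilde\mu$. Letting $t_1\to T$ gives
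(ii), including the fact that $x_t\to y_0$.

For (iii) note that $r_{t_*}=0$. By (\ref{barrier}) the drift of $r_t$ is at
most $C$, and its martingale part has quadratic variation at most $C\ep$. On
$[t_0,t_*]$, in the time $s$, the path solves $\dot x=\nabla S(x)$ up to an
error whose supremum is $O(\sqrt\ep)$ in $L^2$. It agrees with $\gamma$ at
$s=1$, so Gronwall's lemma applies. \qed

On the tangent vectors $(u,\hat c)$ to $C_0\R^m\times\R^N$ we use the norm
$$|(u,\hat c)|_*^2=\int_0^T|\dot u|^2dt
+\ep^{-1}\big(|v_{t_0}|^2+|\hat c|^2\big),$$
with $v$ given by (\ref{var}). Write $|\Phi|_*$ for the dual norm on forms
and $\|\Phi\|_*$ for the corresponding norm in $L^2(\QQ)$. The added term is
$\F_{t_0}$-measurable and does not involve $\dot u$ after $t_0$. Hence $\bK$
and $\bP$ are contractions for $\|\cdot\|_*$ as well.

\begin{lemma}\label{distortion}
Let $\Phi$ be the pull back by $(x,c)$ of a cylindrical $q$-form $\phi$ on
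$\tilde\Omega$. Then
$$|\Phi|_*\le\Xi\,\Xi'\,|\phi|_{x,\beta},\qquad\hbox{and}\qquad
|\phi|_{x,\beta}\le\Xi\,|\Phi|_*\quad\hbox{on }G.$$
Here $\Xi$ and $\Xi'$ do not depend on $\phi$. Each conditional moment of
$\Xi$ given $(x,c)$ is bounded by a constant. The variable $\Xi'$ is a
function of $(x,c)$, and each of its conditional moments given $\F_\tau$ is
bounded by a constant.
\end{lemma}

\pf We bound the linear map $(u,\hat c)\mapsto(h,\hat w)\in H_0\oplus\R^N$
determined by (\ref{var}) and
$\hat c_j=v_{T-\ep j/k}+\sqrt{\ep\theta}\,\hat w_j$, and on $G$ we bound a
right inverse. Taking exterior powers then gives the lemma.

Put $\lambda_t=C(\ep^{-1}+\1_{t\ge t_*}\Theta_t^3)$. By (\ref{drift}) and
the choice of $\rho_0$, for $t\ge t_0$,
\begin{equation}\label{Zhat}
\nabla Z_t=-\frac{1+R_t}{T-t}+O(\lambda_t),\qquad|R_t|\le\tfrac1{10}.
\end{equation}
The derivatives of $Z_t$ in $c$ and $x_{t_*}$ are $O(\lambda_t)$.

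Let $\tau_0=t_0$, and let $\tau_{i+1}$ be the first time after $\tau_i$ at
which $g_tg_{\tau_i}^{-1}$ or its inverse has norm $\sqrt2$. The coefficients
of (\ref{g}) are bounded, so the conditional expectation of
$e^{-l(\tau_{i+1}-\tau_i)}$, given $x$ and $\beta$ up to $\tau_i$, tends to
zero uniformly as $l\to\infty$. Hence the number $\nu$ of these times before
$T$ has all exponential moments for $\E_\beta$, uniformly in $x$.

Let $Y_{t,t'}$ be the propagator of the homogeneous equation for $v$, that
is, of (\ref{var}) with right hand side $\nabla_vZ$. On $[\tau_i,\tau_{i+1}]$
the vector $g_{\tau_i}h_t$ solves an ordinary differential equation. Its
coefficient is (\ref{Zhat}), in the parallel frame, conjugated by
$g_tg_{\tau_i}^{-1}$, and conjugation at most doubles norms. Therefore
$$|Y_{t,t'}|\le2^{\nu}\exp\Big(C\int_{t_0}^T\lambda\Big)
\Big(\frac{T-t}{T-t'}\Big)^{4/5},\qquad t_0\le t'\le t<T.$$
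The inhomogeneous term $f_t$ in the equation satisfies
$|f_t|\le|\dot u_t|+C\lambda_t(|\hat c|+\1_{t\ge t_*}|v_{t_*}|)$. Since
$4/5>1/2$, the inequalities of Hardy and Cauchy--Schwarz give, on $[t_0,T)$,
$$\Big\|\frac{v_t}{T-t}\Big\|_{L^2}+\sup_t\frac{|v_t|}{\sqrt{T-t}}
\le C2^\nu e^{C\int\lambda}\big(\ep^{-1/2}|v_{t_0}|+\|f\|_{L^2}\big).$$
The same bound, used first on $[t_0,t_*]$, controls $\ep^{-1/2}|v_{t_*}|$.
Returning to (\ref{var}) and (\ref{Zhat}) we see that $h\in H_0$. Moreover
the norm of our map is at most a constant times a fixed power of
$$2^\nu\sup_t(|g_t|+|g_t^{-1}|)\cdot
\Big(1+\ep\int_{t_0}^T\lambda^2\Big)\exp\int_{t_0}^T\lambda .$$
The factor involving $\nu$ and $g$ gives $\Xi$. The factor involving
$\lambda$ gives $\Xi'$, by Lemma \ref{law}(i).

Conversely, given $(h,\hat w)$, define $v$ and $\hat c$ as above, and solve
(\ref{var}) for $\dot u_t\in T_{x_t}M$. On $G$ we have $\lambda=C/\ep$. Also
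$|h_t|\le\sqrt{T-t}\,|h|_H$ and $\|h_t/(T-t)\|_{L^2}\le2|h|_H$. So this right
inverse has norm at most $C\sup|g_t|$. \qed

By Lemmas \ref{moments} and \ref{distortion}, on $G$ we have
$|\phi|_x\le C\E_\beta(\Xi|\Phi|_*)\le C(\E_\beta|\Phi|_*^2)^{1/2}$. With
Lemma \ref{law}(ii) this gives
\begin{equation}\label{down}
\|\1_G\phi\|\le C\|\1_G\Phi\|_* .
\end{equation}
In the other direction,
$|\E\{\Phi|\F_\tau\}|_*^2\le\E\{\Xi'^2|\F_\tau\}\,
\E\{\Xi^2|\phi|^2_{x,\beta}|\F_\tau\}$, and
$\E_\beta(\Xi^2|\phi|_{x,\beta}^2)\le C|\phi|_x^2$ by (\ref{equiv}) with
$p=4$. Replacing $\Phi$ by $\E\{\Phi|\F_\tau\}$ changes neither $\bP\Phi$ nor
the integrand of $\bK\Phi$ before $\tau$, and $\tau=T$ on $G$. Hence
\begin{equation}\label{up}
\|\1_G\bK\Phi\|_*+\|\bP\Phi\|_*\le C\|\1_{\TT(b+1,1)}\phi\|.
\end{equation}
For a measurable set $A\subset\tilde\Omega$ let $\pi(A)$ be the essential
supremum of $\PP\{(x,c)\in A\,|\,\F_{t_0}\}$. The same argument, with
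$\F_{t_0}$ in place of $\F_\tau$, gives
\begin{equation}\label{rare}
\|\bP\Phi\|_*\le C\pi(A)^{1/4}\|\phi\|+C\|\1_{A^c}\phi\|.
\end{equation}

\medskip
\noindent{\bf 2.3 \hskip5pt Closability and local homotopy formulae.}
We shall twice use the following approximation. Let $\chi$ be a bounded
function of $(x,c)$ which is Lipschitz for the uniform distance over some
time interval. Extend it to $\R^m$-valued paths with the same Lipschitz
constant, compose with polygonal interpolation, and mollify. This gives
smooth functions of $c$ and finitely many $x_t$, with the same Lipschitz
bound, converging boundedly to $\chi$.

\begin{lemma}\label{domain}
Let $\phi$ be a smooth cylindrical form on $\tilde\Omega$ which vanishes
unless $(x_{t_*},c)$ lies in some compact subset of $U_{b+1}$. Then its pull
back $\Phi$ is in $\Dom d$, and $d\Phi$ is the pull back of $d\phi$. Also
$\bP\Phi\in\CC_{t_0}$, and there are smooth cylindrical forms $\alpha_j$ such
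that the pull backs of $\alpha_j$ and $d\alpha_j$ converge in $L^2$, on $G$,
to $\bK\Phi$ and $\Phi-\bK d\Phi-\bP\Phi$.
\end{lemma}

\pf Since $x_T$ is constant, $\phi$ involves only times up to some $t_1<T$.
Cutting off $Z$ gives a regular drift $Z^l$ on $[0,t_1]$ which agrees with
$Z$ where $\Theta\le3l$, for the relevant $(x_{t_*},c)$. Let $\chi_l$ be a
function of $\sup_{t\le t_1}r_t$, with Lipschitz constant $O(l)$, equal to
$1$ where $\sup_{t\le t_1}\Theta\le l$ and to $0$ where this supremum is at
least $2l$.

Then $\chi_l\Phi$ is also the pull back of $\chi_l\phi$ for the drift $Z^l$.
By the approximation above and weak compactness it lies in the corresponding
space $\CC_{t_1}$. The term $d\chi_l\wedge\Phi$ vanishes off a set of measure
$O(e^{-l})$. By Lemma \ref{distortion} and its proof it is bounded by $l$
times a fixed variable with all moments. So it tends to zero in $L^2$, which
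proves the first assertion. For the rest apply Lemma \ref{basic} and
(\ref{CO}) to $\chi_l\Phi$ and let $l\to\infty$, noting that the solutions
for $Z$ and $Z^l$ coincide on $G$. \qed

Fix a smooth function $\zeta$ of $(x_{t_*},c)$, compactly supported in
$U_{b+1}$ and equal to $1$ near $\bar U_b$.

\begin{corollary}\label{closable}
Exterior differentiation is closable from $\LL^q$ to $\LL^{q+1}$.
\end{corollary}

\pf Suppose $\phi_j\to0$ and $d\phi_j\to\psi$, with $\phi_j$ smooth and
cylindrical. Fix $\ep$, and let $\Phi_j$ be the pull back of $\zeta\phi_j$.
The usual norm on forms over $C_0\R^m\times\R^N$ differs from $|\cdot|_*$ by
a factor with all moments. So Lemmas \ref{law} and \ref{distortion} and
H\"older's inequality show that $\Phi_j\to0$, and that $d\Phi_j$ converges,
in $L^{3/2}$. By integration by parts on Wiener space the limit of $d\Phi_j$
is zero. The second inequality of Lemma \ref{distortion} now gives
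$\int_G|d\phi_j|\,d\tilde\mu\to0$, so $\psi=0$ almost surely on $G$.

Any given $x\in\Omega$ is uniformly close to $y_0$ on $[T-\ep,T]$ when $\ep$
is small. Then $(x,c)\in G$ for all $c$ near $c(x)$. Letting $\ep\to0$ along
a sequence we conclude that $\psi=0$. \qed

Thus $(\LL,d)$ is a Hilbert complex. So is $\tilde\LL$, its tensor product
with the Gaussian de Rham complex of $\R^N$, and the smooth cylindrical forms
are a core for $\tilde\LL$. The Laplacian of the Gaussian complex is at least
$1$ on the orthogonal complement of the constants, and Laplacians add under
tensor products. So each $\phi\in\Dom\EE$ in $\tilde\LL$ splits orthogonally
as
\begin{equation}\label{split}
\phi=\phi_0+\phi^\perp,\qquad\phi_0\in\LL,\qquad
\EE(\phi_0)+\|\phi^\perp\|^2\le\EE(\phi),
\end{equation}
and on $\LL\subset\tilde\LL$ the two meanings of $\EE$ agree.

By a {\it cut-off} we mean a function $\chi:\tilde\Omega\to[0,1]$ which is
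Lipschitz, with constant $\ell$ say, for the distance
$\sup_{t\ge T-2\ep}|x_t-x'_t|+|c-c'|$. For a unit vector $(h,\hat w)$, both
$\hat c$ and $v_t$, $t\ge T-2\ep$, are at most $C\sqrt\ep\,\sup|g|$. The
approximation above and weak compactness therefore give $\chi\in\Dom d$ and
\begin{equation}\label{cutoff}
\begin{gathered}
|d\chi|\le C\ell\sqrt\ep,\\
d(\chi\phi)=\chi\,d\phi+d\chi\wedge\phi,\qquad
d^*(\chi\phi)=\chi\,d^*\phi-(d\chi\wedge)^*\phi .
\end{gathered}
\end{equation}
The last two formulae hold on $\Dom d$ and $\Dom d^*$ respectively, which
$\chi$ preserves. By (\ref{wedge}) the operator $d\chi\wedge$ has norm at
most $C\ell\sqrt\ep$. It follows also that $d$ is local: if $\phi$ vanishes
on a set which is open for the above distance, so does $d\phi$. Unless we say
otherwise, $\ell$ will not depend on $\ep$.

Let $\B$ be the completion, for $\|\cdot\|_*$, of the smooth cylindrical
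forms involving only $c$ and times up to $t_0$. By (\ref{down}) each
$\omega\in\B$ determines $\1_G\omega\in\tilde\LL$, with
$\|\1_G\omega\|\le C\|\omega\|_*$. In the short case let $\B_a$, for
$a\le b$, be the restriction of $\B$ to $\{(x_{t_*},c)\in U_a\}$. For fixed
$\ep$, Lemma \ref{moments} with $p=1,2$ shows that its norm is equivalent to
the product norm of $L^2$ $H$-forms on the unpinned paths over $[0,t_*]$ with
Euclidean $L^2$ forms in $c$. Multiplying by test functions on $U_a$ we see
that $d$ is closable on restrictions of smooth cylindrical forms. Its closure
makes $\B_a$ a Hilbert complex. If a cut-off $\chi$ has its support in $G$,
then $\omega\mapsto\chi\omega$ maps the domain of $d$ in $\B_b$ into that in
$\tilde\LL$, with the Leibniz rule.

\begin{proposition}\label{homotopy}
There are linear maps $K:\tilde\LL^q\to\1_G\tilde\LL^{q-1}$ and
$P:\tilde\LL^q\to\B^q$ with the following properties.
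\begin{enumerate}
\item[(i)] $\|K\phi\|+\|P\phi\|_*\le C\|\1_{\TT(b+1,1)}\phi\|$. If $\phi$
vanishes off $A$ then $\|P\phi\|_*\le C\pi(A)^{1/4}\|\phi\|$.
\item[(ii)] Let $\chi$ be a cut-off with support in $G$ and let
$\phi\in\Dom d$. In the long case assume that $\phi$ vanishes unless
$(x_{t_*},c)\in U_b$. Then $\chi K\phi\in\Dom d$ and
\begin{equation}\label{local}
d(\chi K\phi)=d\chi\wedge K\phi+\chi\,(\phi-Kd\phi-P\phi).
\end{equation}
\item[(iii)] In the short case $K$ and $P$ commute with multiplication by
bounded functions of $(x_{t_*},c)$, and $P$ gives a chain map
$\tilde\LL\to\B_b$. This map fixes cylindrical forms which involve only $c$
and times up to $t_*$.
\end{enumerate}
\end{proposition}

\pf For $\phi$ as in Lemma \ref{domain} set $P_0\phi=\bP\Phi$ and
$K_0\phi=\lim\1_G\alpha_j$. By (\ref{down}) the limit exists and is
determined by $\1_G\bK\Phi$. The bounds in (i) hold for $K_0$ and $P_0$ by
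(\ref{down}), (\ref{up}) and (\ref{rare}). Formula (\ref{local}) for $K_0$
and $P_0$ is the limit of the Leibniz rule for $\chi\alpha_j$, and
$dP_0=P_0d$ by (\ref{CO}). In the short case $\bK$ and $\bP$ commute with
functions of $(x_{t_*},c)$, since these are $\F_{t_0}$-measurable.

Extend by continuity, and put $K\phi=K_0(\zeta\phi)$ and
$P\phi=P_0(\zeta\phi)$. The identities then acquire the extra terms
$K_0(d\zeta\wedge\phi)$ and $P_0(d\zeta\wedge\phi)$. In the long case our
assumption gives $d\zeta\wedge\phi=0$. In the short case the extra terms
vanish over $U_b$, because $d\zeta$ does. \qed

\section{Geodesics of high index and the reduced complex}

From now on $M$ is simply connected and satisfies (C). Fix an integer
$Q\ge2$. By the Morse index theorem the index of an initial segment of a
geodesic from $y_0$ increases to infinity with its length. The index is lower
semi-continuous in the initial direction, and the set of directions is
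compact. So there is $a_0>0$ such that every geodesic $[0,1]\to M$ from $y_0$
with energy at least $a_0$ has index at least $3Q+4$. We use the
constructions of \S2 with
$$a_1=4a_0+2,\qquad b=a_1+2,$$
and write
$$\ZZ=\{(x,c):W(x,c)\le a_0,\ \nabla_cW(x,c)=0\}.$$
In this section we are in the short case.

\medskip
\noindent{\bf 3.1 \hskip5pt A flow in the parameter.}
By Lemma \ref{morse} and compactness there is $\lambda_0>0$ such that
$\Hess_cW$ has at least $3Q+4$ eigenvalues below $-\lambda_0$ at each
critical point with $a_0\le W\le b$. Choose a smooth positive function $f$ on
$\R$ with $-1\le\lambda f(\lambda)\le1/N$ for all $\lambda$, and with
$\lambda f(\lambda)=-1$ for $\lambda\le-\lambda_0$. Define a vector field in
the $c$ directions by
$$V=\zeta\,f(\Hess_cW)\,\nabla_cW,$$
where we take $\zeta\ge0$. Then $dW(V)\ge|V|^2/C$. So the flow $\varphi_t$ of
$-V$, $t\ge0$, maps each $U_a$ into itself. It acts on $(x,c)$ through
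$(x_{t_*},c)$, leaving the path fixed, and it preserves smooth cylindrical
forms. For fixed $\ep$ and $R<\infty$ the operators below are bounded on
$\B_a$, and so Cartan's formula gives
\begin{equation}\label{cartan}
dJ_R+J_Rd=1-\varphi_R^*,\qquad J_R=\int_0^R\varphi_t^*\iota_V\,dt .
\end{equation}

\begin{lemma}\label{flow}
\begin{enumerate}
\item[(i)] Let $\Sigma\subset\bar U_b$ be compact and disjoint from $\ZZ$,
and let $R<\infty$. If $\ep$ is small enough then every $\omega\in\B_b$ of
degree at most $Q$ which vanishes off $\Sigma$ satisfies
$$\|J_R\omega\|_*\le C\|\omega\|_*,\qquad
\|\varphi_R^*\omega\|_*\le Ce^{-R}\|\omega\|_*,$$
with $C$ independent of $R$.
\item[(ii)] For small $\ep$ the following holds whenever
$a_0+2\le a\le a'\le b$ and $q\le Q$. Let $\omega\in\B^q_{a'}$ be closed, and
suppose $\omega=d\eta$ in $\B_a$. Then there are $\alpha\in\B_{a'}^{q-1}$ and
$\alpha'\in\B_a^{q-2}$ with $d\alpha=\omega$ in $\B_{a'}$, with
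$\alpha-d\alpha'=\eta$ in $\B_a$, and with
$\|\alpha\|_*+\|\alpha'\|_*\le C(\|\omega\|_*+\|\eta\|_*)$.
\end{enumerate}
\end{lemma}

\pf In the definition of $|\cdot|_*$ multiply $|v_{t_*}|$ by
$1+\sup|\partial_xV|$. This gives a uniformly equivalent norm. Under the
derivative of the flow, the square of this norm grows at rate at most
$2|\partial_cV|+1$. Changing the variable $c$ by $\varphi_t$ we get
$$\|\varphi_t^*\omega\|_*^2\le C\int|\omega|_*^2\,
\exp\Big(\int_0^t\big[\,\mathfrak m-\ep^{-1}dW(V)\big]\Big)\,d\QQ,$$
where $\mathfrak m=Q(2|\partial_cV|+1)+{\rm div}_cV$. The outer integral is
over $\varphi_t(U_b)$, and the inner one is along the trajectory arriving at
the given point.

At a critical point with $a_0\le W\le b$ the matrix
$\partial_cV=f(\Hess_cW)\Hess_cW$ has norm at most $1$ and trace at most
$-3Q-3$. So $\mathfrak m\le-3$ there. Away from critical points $dW(V)>0$ in
$\bar U_b$. The trajectories in $\bar U_b$ which reach $\Sigma$ within time
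$R$ fill a compact set. It is disjoint from $\ZZ$, as the points of $\ZZ$ are
fixed by the flow. On this set, for small $\ep$,
$$\mathfrak m-\ep^{-1}dW(V)\le-2-|V|^2/(C\ep).$$
This bounds $\varphi_t^*\omega$. Next,
$|\iota_V\omega|_*\le\ep^{-1/2}|V||\omega|_*$, and $|V|$ changes by a bounded
factor in unit time along the flow. The term $-|V|^2/(C\ep)$ therefore gives
$$\|\varphi_t^*\iota_V\omega\|_*\le Ce^{-t}(t\wedge1)^{-1/2}\|\omega\|_*,
\qquad t\le R,$$
which proves (i).

Trajectories reaching $\{W\ge a_0+1\}$ have always been in that set. For
forms supported there, the estimates thus hold on every $\B_a$ and for all
$R$ at once. So $J=J_\infty$ is bounded on such forms, and $dJ+Jd=1$. Let
$\zeta_1$ be a smooth function of $W$, equal to $1$ for $W\le a_0+1$ and to
$0$ for $W\ge a_0+\frac32$. Then (ii) holds with
$$\alpha=\zeta_1\eta+J\big(\omega-d(\zeta_1\eta)\big),\qquad
\alpha'=-J\big((1-\zeta_1)\eta\big).$$
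\qed

In particular, for the levels in (ii), restriction
$H^q(\B_{a'})\to H^q(\B_a)$ is an isomorphism when $q<Q$. Cohomology here and
below is kernel modulo image, with no closure taken.

\medskip
\noindent{\bf 3.2 \hskip5pt Periods.}
As $M$ is simply connected, the groups $H^j(\cdot\,;\R)$ of the spaces of
paths from $y_0$ to $x$ form a constant local system over $x\in M$. We
identify them with $H^j=H^j(\Omega;\R)$. Above the level $a_0$, Morse theory
attaches only cells of dimension at least $3Q+4$; see \cite[\S\S17, 22]{Mil63},
where degenerate critical points are dealt with by approximation. So by Lemma
\ref{morse}(ii) the continuous map $(x,c)\mapsto\gamma_{x,c}$ gives
\begin{equation}\label{fibre}
H^j(U_a(x);\R)\cong H^j,\qquad j\le Q,\quad a_0<a\le b .
\end{equation}

\begin{proposition}\label{reduced}
For small $\ep$ and $q<Q$, integration over $q$-cycles in the variable $c$
gives an isomorphism $H^q(\B_{a_1})\cong H^q(\Omega;\R)$.
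\end{proposition}

\pf Fix $\ep$; constants in this proof may depend on it. Call the degree of a
form in $dc$ its vertical degree, and let $d_c$ be the part of $d$ which
differentiates in $c$.

Given levels $a_1\le a<a'\le b$, cover $M$ by finitely many small balls
$O_i$, with centres $p_i$ and a subordinate partition of unity $\psi_i$.
Choose the balls so small that
$$U_a(x)\subset N_i\subset U_{a'}(x),\qquad x\in O_i,$$
where $N_i$ is a closed sublevel set of $W(p_i,\cdot)$ at a regular value.
Hodge theory on the compact manifold $N_i$, with absolute boundary
conditions, gives $L^2$ bounded operators $h_i$ of degree $-1$, continuous on
smooth forms, with $d_ch_i+h_id_c=1-\pi_i$. Here $\pi_i$ is the projection
onto the harmonic forms. Letting these act in $c$, with the graded sign rule,
put $h=\sum_i\psi_i(x_{t_*})h_i$. This maps $\B_{a'}$ to $\B_a$ and preserves
restrictions of smooth cylindrical forms. Hence it respects the domains of
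$d$, and for closed $\omega$
\begin{equation}\label{vertical}
\omega-dh\omega=\sum_i\psi_i\,\pi_i\omega-\sum_id\psi_i\wedge h_i\omega .
\end{equation}

For $j\le Q$ let $e_{i\nu}$ be the harmonic $j$-forms on $N_i$ representing a
fixed basis of $H^j$, and set $e_\nu=\sum_i\psi_ie_{i\nu}$. Let $\omega$ be
closed, of degree $p$, with no terms of vertical degree above $j$. Its part
of vertical degree $j$ is $d_c$-closed. By (\ref{fibre}) the class of that
part has coordinates $\omega_\nu$, which we call its periods. They are $L^2$
$H$-forms of degree $p-j$ on the unpinned path space. Over $O_i$ the period
$\omega_\nu$ is the coefficient of $e_{i\nu}$ in $\pi_i\omega$. Taking this
coefficient commutes with $d$. So $\psi_i\omega_\nu\in\Dom d$ and
$d(\psi_i\omega_\nu)=d\psi_i\wedge\omega_\nu$. Summing over $i$ shows that
$\omega_\nu$ is closed.

We now have two operations, each of which may lower the level slightly.
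\begin{enumerate}
\item[(a)] If the periods vanish then, by (\ref{vertical}), subtracting
$dh\omega$ removes the part of vertical degree $j$.
\item[(b)] If $j<p$ then $\omega_\nu=d\eta_\nu$ by Corollary \ref{path}.
Subtracting $d\sum_\nu\eta_\nu\wedge e_\nu$ makes the periods vanish. Indeed
$de_\nu=\sum_id\psi_i\wedge e_{i\nu}$ has zero periods, since
$\sum_id\psi_i=0$.
\end{enumerate}
Only finitely many steps will be needed, so we can start at level $b$ and
finish at level $a_1$.

For a closed $q$-form take $j=q$. The periods are constants, by Corollary
\ref{path}, and they vanish for exact forms. This defines maps
$H^q(\B_a)\to H^q$ compatible with restriction. If the periods of a closed
form in $\B^q_b$ vanish, alternate use of (a) and (b) shows that it is exact
in $\B_{a_1}$.

Conversely let $e$ be a linear combination of the $e_\nu$ of degree $q$, with
constant coefficients. Then $de$ is closed, has vertical degree $q$, and has
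zero periods. Starting with (a) we find $de=d\eta$, where $\eta$ has vertical
degree less than $q$. So $e-\eta$ is closed and has the prescribed periods.
Since restriction $H^q(\B_b)\to H^q(\B_{a_1})$ is an isomorphism, the result
follows. \qed

\section{From local homotopy formulae to the Hodge theorem}

{\bf 4.1 \hskip5pt An estimate away from the short geodesics.}
Set
$$\OO_1=\TT(a_1,\tfrac1{16})\;\subset\;\OO_2=\TT(a_1+1,\tfrac14)
\;\subset\;G .$$
Using functions of $W(x_{t_*},c)$ and $\sup r_t$, choose a cut-off $\chi$
with support in $G$ and equal to $1$ on $\OO_2$. Choose also a cut-off
$\chi'$ equal to $0$ on $\OO_1$ and to $1$ off $\OO_2$.

Let $\mathcal G$ be the compact set of geodesics $\gamma:[0,1]\to M$ with
$\gamma(0)=y_0$ and energy at most $4a_0$. For $x\in\Omega$ define
$$D_\ep(x)=\min_{\gamma\in\mathcal G}\ \sup_{0\le s\le1}
\dist\big(x_{T-\ep s},\gamma(s)\big).$$
An initial segment of an element of $\mathcal G$, reparametrised on $[0,1]$,
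is again in $\mathcal G$. So $D_\ep$ is non-decreasing in $\ep$. Comparison
with the constant geodesic shows that $D_\ep(x)\to0$ as $\ep\to0$. By Lemma
\ref{morse}(i) and compactness there is $\delta>0$, independent of $\ep$,
such that
\begin{equation}\label{inner}
\{D_\ep\le2\delta,\ |c-c(x)|\le2\delta\}\subset\OO_1 .
\end{equation}

\begin{lemma}\label{shell}
For small $\ep$ and $q<Q$ we have $\|\phi\|^2\le C\EE(\phi)$ for every
$\phi\in\LL^q\cap\Dom\EE$ which vanishes off
$\{D_\ep\le2\delta,\ D_{(1+\kappa)\ep}\ge\delta\}$.
\end{lemma}

\pf For $(y,c)\in\ZZ$ the path $\gamma_{y,c}$ is a geodesic on
$[0,1+\kappa]$. Reparametrised on $[0,1]$ it lies in $\mathcal G$, since
$(1+\kappa)^2\le4$. Choose $\eta>0$ so that, for $(y,c)$ within $2\eta$ of
$\ZZ$, the path $\gamma_{y,c}$ is within $\delta/2$ of such a geodesic on
$[0,1+\kappa]$.

Regard $\phi$ as an element of $\tilde\LL$. Multiply it by a cut-off which is
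$1$ for $|c-c(x)|\le\delta$ and $0$ for $|c-c(x)|\ge2\delta$. For small $\ep$
this retains at least half of the norm. With a second cut-off split the
result as $\phi_1+\phi_2$, where $(x_{t_*},c)$ is within $2\eta$ of $\ZZ$ on
the support of $\phi_1$, and at least $\eta$ from $\ZZ$ on that of $\phi_2$.
Both vanish off $\OO_1$ by (\ref{inner}), and
$\EE(\phi_i)\le C\EE(\phi)+C\ep\|\phi\|^2$ by (\ref{cutoff}).

It suffices to find $\alpha_i\in\Dom d$ with
\begin{equation}\label{solve}
\|\alpha_i\|\le C\|\phi_i\|,\qquad
\|\phi_i-d\alpha_i\|\le C\|d\phi_i\|+\tfrac12\|\phi_i\| .
\end{equation}
For then the identity
$\|\phi_i\|^2=\langle d^*\phi_i,\alpha_i\rangle
+\langle\phi_i,\phi_i-d\alpha_i\rangle$ gives $\|\phi_i\|^2\le C\EE(\phi_i)$.
Hence $\|\phi\|^2\le C\EE(\phi)+C\ep\|\phi\|^2$, and the last term can be
absorbed.

For $\phi_1$ use the long case and take $\alpha_1=\chi K\phi_1$. By
(\ref{local}),
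$$\phi_1-d\alpha_1=\chi Kd\phi_1+\chi P\phi_1-d\chi\wedge K\phi_1 .$$
Where $\phi_1\ne0$ we have $D_{(1+\kappa)\ep}\ge\delta$. There, by the choice
of $\eta$, the path $s\mapsto x_{T-\ep s}$ is at distance at least $\delta/2$
from $\gamma_{x_{t_*},c}$ somewhere on $[0,1+\kappa]$. Lemma \ref{law}(iii)
and Proposition \ref{homotopy}(i) give $\|P\phi_1\|_*=o(1)\|\phi_1\|$ as
$\ep\to0$. The last term is $O(\sqrt\ep)\|\phi_1\|$, so (\ref{solve}) holds.

For $\phi_2$ use the short case and take
$\alpha_2=\chi(K\phi_2+J_RP\phi_2)$. By (\ref{local}) and (\ref{cartan}),
$$\phi_2-d\alpha_2=\chi\big(Kd\phi_2+J_RPd\phi_2+\varphi_R^*P\phi_2\big)
-d\chi\wedge\big(K\phi_2+J_RP\phi_2\big).$$
The forms $P\phi_2$ and $Pd\phi_2$ vanish off a fixed compact set disjoint
from $\ZZ$. So (\ref{solve}) follows from Lemma \ref{flow}(i), on choosing
first $R$ large and then $\ep$ small. \qed

\begin{proposition}\label{far}
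For small $\ep$ and $q<Q$ we have $\|\phi\|^2\le C\EE(\phi)$ for every
$\phi\in\tilde\LL^q\cap\Dom\EE$ which vanishes on $\OO_1$.
\end{proposition}

\pf For $j\ge0$ let $\ep_j=\ep(1+\kappa)^{-j}$ and
$\delta_j=\delta(2-\frac1{j+1})$. Let $f_j$ be the function of $D_{\ep_j}$
which is $1$ up to $\delta_j$, is $0$ from $\delta_{j+1}$ on, and is linear
in between. By the monotonicity of $D_\ep$, if $f_j>0$ then $f_{j+1}=1$. Also
$f_j\to1$ everywhere. So $\chi_0=f_0$ and $\chi_j=f_j-f_{j-1}$, $j\ge1$, form
a partition of unity on $\Omega$, with at most two non-zero terms at each
point.

For $j\ge1$ the function $\chi_j$ vanishes off the set in Lemma \ref{shell}
with $\ep_j$ in place of $\ep$. By (\ref{cutoff}),
$|d\chi_j|\le Cj^2\sqrt{\ep_j}$. Thus for $\psi\in\LL^q\cap\Dom\EE$
$$\sum_{j\ge1}\|\chi_j\psi\|^2\le C\sum_{j\ge1}\EE(\chi_j\psi)
\le C\EE(\psi)+C\sum_{j\ge1}j^4\ep_j\|\psi\|^2 .$$
The last sum is $O(\ep)\|\psi\|^2$, and
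$\|\psi\|^2\le2\sum_{j\ge0}\|\chi_j\psi\|^2$. For small $\ep$ we obtain
\begin{equation}\label{infinity}
\|\psi\|^2\le C\EE(\psi)+C\|\1_{D_\ep\le2\delta}\,\psi\|^2 .
\end{equation}

Apply this to $\psi=\phi_0$ from (\ref{split}). On the set in (\ref{inner})
we have $\phi_0=-\phi^\perp$. The event $|c-c(x)|\le2\delta$ is independent
of $x$ and, for small $\ep$, has probability at least $\frac12$. So
$\|\1_{D_\ep\le2\delta}\,\phi_0\|^2\le2\|\phi^\perp\|^2$, and (\ref{split})
completes the proof. \qed

\medskip
\noindent{\bf 4.2 \hskip5pt Proof of the Theorem.}
Closability is Corollary \ref{closable}. Let $K$ and $P$ be the operators of
the short case. Repeat the construction of $P$ with $\rho/4$ in place of
$\rho$, so with $16r_t$ in place of $r_t$, and restrict to $U_{a_1}$. By
Proposition \ref{homotopy} this gives a chain map
$$P':\tilde\LL\to\B_{a_1},\qquad\|P'\phi\|_*\le C\|\1_{\OO_1}\phi\|.$$
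Since $\chi=1$ on $\OO_1$, the form $P'(\chi\omega)$ is the restriction of
$\omega$ for every $\omega\in\B_b$.

Consider the mapping cone of $P'$. This is the Hilbert complex
$\tilde\LL^q\oplus\B_{a_1}^{q-1}$, with
$$\partial(\phi,\eta)=(d\phi,\;P'\phi-d\eta),\qquad
\partial^*(\phi,\eta)=(d^*\phi+P'^*\eta,\;-d^*\eta).$$
We show that for small $\ep$ it is exact in each degree $q<Q$. Let
$z=(\phi,\eta)$ have degree $q$, with $\partial z=0$ and
$z\in\Dom\partial^*$.

First we show that $\phi$ is small outside $\OO_2$. Since $\chi'$ vanishes on
$\OO_1$, we have $\chi'P'^*\eta=0$. So
$\|\chi'd^*\phi\|\le\|\partial^*z\|$, while $d\phi=0$. Proposition \ref{far}
and (\ref{cutoff}) give
\begin{equation}\label{outside}
\|\chi'\phi\|\le C\|\partial^*z\|+C\sqrt\ep\,\|z\| .
\end{equation}

Next we solve the equation $\partial z_1=z$ on $\OO_2$. The form
$\omega=P\phi\in\B_b$ is closed. Applying $P'$ to (\ref{local}) gives
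$dP'(\chi K\phi)=P'\phi-\omega=d\eta-\omega$. So in $\B_{a_1}$ we have
$\omega=d\eta_1$, where $\eta_1=\eta-P'(\chi K\phi)$. Lemma \ref{flow}(ii)
provides $\alpha\in\B_b$ and $\alpha'\in\B_{a_1}$ with $d\alpha=\omega$ and
$\alpha-d\alpha'=\eta_1$. Set $z_1=(\chi(K\phi+\alpha),\alpha')$. By
(\ref{local}) again,
$$z-\partial z_1=(\phi',0),\qquad
\phi'=(1-\chi)\phi-d\chi\wedge(K\phi+\alpha).$$
Here $\phi'$ vanishes on $\OO_2$, and $\|z_1\|+\|\phi'\|\le C\|z\|$ with $C$
independent of $\ep$.

As $\chi'=1$ off $\OO_2$, estimate (\ref{outside}) now yields
$$\|z\|^2=\langle\partial^*z,z_1\rangle+\langle\chi'\phi,\phi'\rangle
\le C\|z\|\,\|\partial^*z\|+C\sqrt\ep\,\|z\|^2 .$$
For small $\ep$ we conclude that $\|z\|\le C\|\partial^*z\|$ on
$\ker\partial\cap\Dom\partial^*$. A closed densely defined operator whose
adjoint is bounded below is surjective. Applying this to $\partial$ as a map
into the Hilbert space $\ker\partial$ proves exactness in degree $q$.

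Exactness in degrees $q$ and $q+1$ implies that $P'$ induces an isomorphism
on $H^q$. Also $H^q(\LL)=H^q(\tilde\LL)$, since by (\ref{split}) the
orthogonal complement of $\LL$ is an exact subcomplex. With Proposition
\ref{reduced} we get
$$H^q(\LL)\cong H^q(\tilde\LL)\cong H^q(\B_{a_1})\cong H^q(\Omega;\R),
\qquad q\le Q-2 .$$
The two ends of this chain do not depend on $Q$, which was arbitrary. So they
are isomorphic for every $q$.

These groups are finite dimensional, being the cohomology groups of the
compact manifolds $N_i$ of \S3.2. Thus the image of $d$ has finite
codimension in the kernel of $d$, and so it is closed, in every degree. The
Hodge decomposition, the isomorphism $\ker\Delta^q\cong H^q(\LL)$ and the gap
in the spectrum are then general facts about Hilbert complexes with closed
ranges \cite[\S2]{BL92}. \hfill\rule{3mm}{3mm}

\subsubsection*{Special cases}
\begin{enumerate}
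\item[(1)] Suppose $Ric\ge(n-1)K_0>0$. By the proof of Myers' theorem every
geodesic segment longer than $\pi/\sqrt{K_0}$ has positive index. The index
therefore grows at least linearly with length, and (C) holds. So
(\ref{hodge}) is true for every compact simply connected manifold of positive
Ricci curvature, for all end points and all $T$.

\item[(2)] Give $S^n$, $n\ge2$, any metric of positive Ricci curvature. Its
loop space has a one dimensional space of $L^2$ harmonic $q$-forms when $n-1$
divides $q$, and no non-zero ones otherwise. For ${\mathbb C}P^l$ with the
Fubini--Study metric the dimension is one when $q\equiv0$ or $1$ modulo $2l$,
and zero otherwise.

\item[(3)] Condition (C) also holds if all unit speed geodesics from $y_0$
return to $y_0$ at a common time, since every multiple of that time is then a
conjugate time. The Theorem thus applies to all Zoll metrics on spheres,
whatever the sign of their curvature.
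\end{enumerate}

\begin{thebibliography}{ELL99}

\bibitem[Aid11]{Aid11}
S.~Aida.
\newblock Vanishing of one dimensional $L^2$-cohomologies of loop groups.
\newblock {\em J. Funct. Anal.}, 261, 2011. arXiv:1108.5564.

\bibitem[Aid15]{Aid15}
S.~Aida.
\newblock Asymptotics of spectral gaps on loop spaces over a class of
Riemannian manifolds.
\newblock {\em J. Funct. Anal.}, 269, 2015. arXiv:1401.6739.

\bibitem[Aid25]{Aid25}
S.~Aida.
\newblock Asymptotics of lowlying Dirichlet eigenvalues of Witten Laplacians
on domains in pinned path groups.
\newblock arXiv:2512.09419, 2025.

\bibitem[BL92]{BL92}
J.~Br\"uning and M.~Lesch.
\newblock Hilbert complexes.
\newblock {\em J. Funct. Anal.}, 108:88--132, 1992.

\bibitem[DX84]{DX84}
H.~Donnelly and F.~Xavier.
\newblock On the differential form spectrum of negatively curved Riemannian
manifolds.
\newblock {\em Amer. J. Math.}, 106:169--185, 1984.

\bibitem[Ebe02]{Ebe02}
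A.~Eberle.
\newblock Absence of spectral gaps on a class of loop spaces.
\newblock {\em J. Math. Pures Appl.}, 81:915--955, 2002.

\bibitem[Ebe03]{Ebe03}
A.~Eberle.
\newblock Local spectral gaps on loop spaces.
\newblock {\em J. Math. Pures Appl.}, 82:313--365, 2003.

\bibitem[EL03]{EL03}
K.~D. Elworthy and Xue-Mei Li.
\newblock Some families of $q$-vector fields on path spaces.
\newblock {\em Infin. Dimens. Anal. Quantum Probab. Relat. Top.}, 6 (suppl.),
2003.

\bibitem[EL06]{EL06}
K.~D. Elworthy and Xue-Mei Li.
\newblock Geometric stochastic analysis on path spaces.
\newblock In {\em Proc. International Congress of Mathematicians, Madrid},
2006. arXiv:1911.09764.

\bibitem[EL08]{EL08}
K.~D. Elworthy and Xue-Mei Li.
\newblock An $L^2$ theory for differential forms on path spaces I.
\newblock {\em J. Funct. Anal.}, 254:196--245, 2008.

\bibitem[ELL99]{ELL99}
K.~D. Elworthy, Y.~Le~Jan, and Xue-Mei Li.
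\newblock {\em On the geometry of diffusion operators and stochastic flows,
Lecture Notes in Mathematics 1720}.
\newblock Springer, 1999.

\bibitem[ET81]{ET81}
K.~D. Elworthy and A.~Truman.
\newblock Classical mechanics, the diffusion (heat) equation and the
Schr\"odinger equation on a Riemannian manifold.
\newblock {\em J. Math. Phys.}, 22:2144--2166, 1981.

\bibitem[EYa13]{EYa13}
K.~D. Elworthy and Y.~Yang.
\newblock The vanishing of $L^2$ harmonic one-forms on based path spaces.
\newblock {\em J. Funct. Anal.}, 264, 2013. arXiv:1204.0120.

\bibitem[EY93]{EY93}
K.~D. Elworthy and M.~Yor.
\newblock Conditional expectations for derivatives of certain stochastic
flows.
\newblock In {\em S\'em. de Prob. XXVII, Lecture Notes in Mathematics 1557},
pages 159--172. Springer, 1993.

\bibitem[FF97]{FF97}
S.~Fang and J.~Franchi.
\newblock De Rham--Hodge--Kodaira operator on loop groups.
\newblock {\em J. Funct. Anal.}, 148:391--407, 1997.

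\bibitem[Hsu02]{Hsu02}
E.~P. Hsu.
\newblock {\em Stochastic analysis on manifolds}.
\newblock American Mathematical Society, 2002.

\bibitem[Kus91]{Kus91}
S.~Kusuoka.
\newblock De Rham cohomology of Wiener--Riemannian manifolds.
\newblock In {\em Proc. International Congress of Mathematicians, Kyoto
1990}. Springer, 1991.

\bibitem[L\'ea96]{Lea96}
R.~L\'eandre.
\newblock Cohomologie de Bismut--Nualart--Pardoux et cohomologie de
Hochschild enti\`ere.
\newblock In {\em S\'em. de Prob. XXX}, pages 68--99. Springer, 1996.

\bibitem[Mil63]{Mil63}
J.~Milnor.
\newblock {\em Morse theory}.
\newblock Princeton University Press, 1963.

\bibitem[Shi86]{Shi86}
I.~Shigekawa.
\newblock De Rham--Hodge--Kodaira's decomposition on an abstract Wiener
space.
\newblock {\em J. Math. Kyoto Univ.}, 26:191--202, 1986.

\bibitem[Wit82]{Wit82}
E.~Witten.
\newblock Supersymmetry and Morse theory.
\newblock {\em J. Differential Geom.}, 17:661--692, 1982.

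\bibitem[Yan11]{Yan11}
Y.~Yang.
\newblock Generalised Clark--Ocone formulae for differential forms.
\newblock arXiv:1111.1194, 2011.

\end{thebibliography}
\end{document}
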